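\documentclass[aps,pre,preprint,a4paper]{revtex4-1}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Generic failure of Yau's nodal bound in the presence of an elliptic geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Yau conjectured that the nodal set of a Laplace eigenfunction with frequency $\lambda$ has area $O(\lambda)$. Smooth counterexamples have recently been found on a few special manifolds. We show that such failure is generic in an open set of metrics. On every closed manifold of dimension $n\geq3$, a Baire-generic smooth metric with an elliptic closed geodesic has a sequence of eigenfunctions whose nodal areas exceed $\lambda^{1+\beta}$, where $\beta>0$ depends only on $n$. In particular, the bound fails by a power of $\lambda$ already in dimension three. The proof builds a semiclassical wave from an amplitude and a phase, and treats the equations obeyed by these data as equations for the metric. Because the phase is allowed to be complex, the wave can be controlled where it is exponentially small, and this is where the excess nodal area is placed.
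\end{abstract}

\maketitle

\section{Introduction}
A real solution of the Helmholtz equation
\begin{align}\label{helmholtz}
\Delta_g\psi+\lambda^2\psi=0
\end{align}
on a closed $n$-dimensional Riemannian manifold is expected to change sign about once per wavelength. Yau \cite{Yau} accordingly conjectured that the area $|\mathcal{Z}(\psi)|$ of its zero set, meaning the $(n-1)$-dimensional Hausdorff measure, lies between two constant multiples of $\lambda$. Donnelly and Fefferman \cite{DF} proved this for analytic metrics. For smooth metrics, Logunov \cite{Logunov} proved the lower bound, along with an upper bound by a power of $\lambda$. Regularity classes between these two are treated in Ref.\,\cite{Li}. The linear upper bound, however, is false. Reference\,\cite{OpenAI1} gives smooth metrics on $S^3$ and $S^2\times\mathbb{T}^2$ for which $|\mathcal{Z}(\psi)|/\lambda$ is unbounded, and Ref.\,\cite{OpenAI2} gives a smooth metric on $S^4\times S^1$ for which this ratio grows like a power of $\lambda$. These are specially constructed metrics on particular manifolds. They leave open whether Yau's bound holds for generic metrics, and whether in dimension three it holds up to a factor $\lambda^{o(1)}$.

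This article answers both questions in the negative. Let $M$ be any closed connected manifold with $n\geq3$. The smooth metrics on $M$ that possess an elliptic closed geodesic form a nonempty open set $\mathcal{E}$. We will prove that every metric in a residual subset of $\mathcal{E}$ has eigenfunctions with
\begin{align}\label{main_bound}
|\mathcal{Z}(\psi_j)|\geq\lambda_j^{1+\beta},\qquad\lambda_j\rightarrow\infty,
\end{align}
where $\beta>0$ depends only on $n$.

Part of our method can be phrased in the language of Burby and Qin \cite{BQ}. Following Keller \cite{Keller} and Maslov, they take the state of a semiclassical wave to be a Lagrangian submanifold $\Lambda$, a density $\mu$ on $\Lambda$, and a phase. If $D$ is the symbol of the wave operator, a state is physically realizable when
\begin{align}\label{geometric}
D|\Lambda=0,\qquad L_{X_D}\mu=0,
\end{align}
and the Bohr-Sommerfeld condition holds. These conditions are indifferent to the focusing of rays. Equations\,(\ref{geometric}) are also linear in $D$, so we may choose the state first and then solve for a nearby operator that realizes it. We will do this for complex $\Lambda$, in the sense of Ref.\,\cite{Maslov}, and to all orders. The outcome is a true eigenfunction whose exponentially small tail is known with small \emph{relative} error, and can therefore be redesigned.

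Borrowed ingredients are credited where they appear. Any use of an irregular exponential envelope to produce nodal area should be presumed to overlap with Refs.\,\cite{OpenAI1,OpenAI2}. We claim no priority for that general strategy, although we use no result from those works. Our contribution is Eq.\,(\ref{main_bound}) and the two steps that make it possible: a controlled tail near an arbitrary metric in $\mathcal{E}$, and a self-similar refinement of the envelope that works in dimension three.

Section\,\ref{exact} explains how an approximate wave is made into an eigenfunction. Section\,\ref{beam} constructs a wave on an elliptic geodesic and continues it to all of $M$. In Section\,\ref{envelope} we design a new envelope for its tail, and in Section\,\ref{nodal} we realize that envelope and prove the main result, Theorem\,\ref{main}. Section\,\ref{discussion} discusses what remains open.

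\section{When is an approximate wave an eigenfunction?\label{exact}}
An approximate solution of Eq.\,(\ref{helmholtz}) carries no information about the sign of any eigenfunction of $g$ in regions where it is small. We will therefore leave the wave alone and move the operator. Set $h=1/\lambda$ and $m=n-1$. Unless stated otherwise, divergences, gradients, and integrals refer to $g$. It is convenient to work with the class of operators
\begin{align}\label{class}
Lu=-h^2\dv(\sigma\,du)+(q-1)u,
\end{align}
where the \emph{coefficients} $(\sigma,q)$ are a smooth real symmetric contravariant tensor and a smooth real function, close to $(g^{-1},0)$.

Errors will be measured against a positive weight $W$, which may depend on $h$. We write $f=O_W(h^p)$ when
\begin{align}
|\partial^\alpha f|\leq C_\alpha h^{p-2|\alpha|}W
\end{align}
for every $\alpha$, with $C_\alpha$ independent of $h$. We write $O_W(h^\infty)$ when this holds for every $p$.

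Hiding an error in the coefficients is an old device in the theory of unique continuation \cite{Plis}, and here it takes an explicit form. Let $u$ and $r$ be real and smooth, with $d_u=u^2+|\nabla u|^2>0$ on the support of $r$. The product rule gives
\begin{align}\label{absorb}
r=\dv(a_1\nabla u)+a_0u,\qquad a_1=\frac{ru}{d_u},\qquad a_0=a_1-\dv\left(\frac{r\nabla u}{d_u}\right).
\end{align}
Replacing $(\sigma,q)$ with $(\sigma+h^{-2}a_1g^{-1},q-a_0)$ therefore changes $Lu$ into $Lu-r$. We call this \emph{absorbing} $r$. If, on the support of $r$,
\begin{align}\label{absorb_hyp}
u=O_W(h^{-p}),\qquad |u|+|\nabla u|\geq h^pW,\qquad r=O_W(h^{K-p}),
\end{align}
then the quotient rule shows that the coefficients change by $O(h^{K-C(p,k)})$ in $C^k$. The exponent $C(p,k)$ does not depend on $K$.

Nothing is lost by working with Eq.\,(\ref{class}) in place of Laplacians, as the following theorem shows.

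\begin{thm}\label{convert}
Fix $g$ and an integer $k>n/2$. There are $\eta_1,C>0$ with the following property. Suppose that $0<h\leq1$, that
\begin{align}
\|\sigma-g^{-1}\|_{C^{k+1}}+\|q\|_{C^{k+1}}<\eta\leq\eta_1,
\end{align}
and that $Lu=0$ for a real $u\not\equiv0$. Then there are a smooth metric $\tilde g$ with $\|\tilde g-g\|_{H^k}\leq C\eta$ and a smooth function $w>0$ such that $h^{-2}$ is a simple eigenvalue of $-\Delta_{\tilde g}$, with eigenfunction $u/w$.
\end{thm}
\begin{proof}
We first make the kernel of $L$ one-dimensional. Let $\chi\geq0$ be a nonzero cutoff supported where $u\neq0$. The quadratic form $\int\chi u^2|\nabla(f/u)|^2$ belongs to an operator $-\dv(\chi\nabla\,\cdot)+\text{potential}$, which annihilates $u$. If the form vanishes at $f\in\ker L$, then $f$ is a multiple of $u$ on an open set, and hence everywhere by unique continuation. Add $t$ times this operator to $L$. By first-order perturbation theory \cite{Kato}, all but one of the eigenvalue branches through zero have positive slope. For small $t>0$ the kernel is thus $\mathbb{R}u$, and the hypothesis on the coefficients still holds.

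Next set $\kappa=(w^4\det(\sigma g))^{1/(n-2)}$ and consider the equation
\begin{align}\label{yamabe}
Lw+\kappa w=0.
\end{align}
It is satisfied by $w=1$ when $(\sigma,q)=(g^{-1},0)$, and its linearization there is $-h^2\Delta_g+4/(n-2)$. This operator is an isomorphism onto $H^k$, uniformly in $h$, if its domain is given the norm $\|\cdot\|_{H^k}+h^2\|\cdot\|_{H^{k+2}}$. Since $H^k$ is an algebra, the contraction principle gives a solution with $\|w-1\|_{H^k}\leq C\eta$. It is positive, and it is smooth by elliptic regularity. Define $\tilde g^{-1}=\sigma/\kappa$. The volume of $\tilde g$ has density $\kappa^{n/2}\det(\sigma g)^{-1/2}=\kappa w^2$ relative to that of $g$. By Eq.\,(\ref{yamabe}),
\begin{align}
wL(wf)=-h^2\dv(w^2\sigma\,df)-\kappa w^2f=\kappa w^2(-h^2\Delta_{\tilde g}-1)f
\end{align}
for every $f$, which proves the theorem.
\end{proof}

\section{Geometric waves on an elliptic geodesic\label{beam}}
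We call a prime closed geodesic \emph{elliptic} if its linearized Poincar\'e map has $2m$ distinct eigenvalues on the unit circle. Such a geodesic persists under perturbation, so $\mathcal{E}$ is open in the $C^\infty$ topology. It is also nonempty, since any $M$ contains a solid tube $S^1\times D^m$, on which we may prescribe the metric $(1-\sum a_j^2y_j^2)\,ds^2+dy^2$ with generic small $a_j$.

An elliptic geodesic carries a Gaussian beam \cite{BB,Ralston,Maslov}, which we write as $U=e^{i\Phi/h}$ with $\Phi=S+h\Phi_1+\cdots$. In the language of Eq.\,(\ref{geometric}), $\Lambda$ is the graph of the complex form $dS$, the density is $e^{2i\Phi_1}$ times the volume, and the Bohr-Sommerfeld condition makes $U$ single-valued. The classical construction satisfies these conditions only as Taylor series along the geodesic. We need them on an open set, and will obtain this by solving for the operator.

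We also need the tail of the beam to be flexible. For a real function $\varphi$ with gradient $p\neq0$ and Hessian $H$, and a unit vector $e\perp p$, set
\begin{align}\label{bracket}
b(p,H,e)=H(e,e)+\frac{H(p,p)}{1+|p|^2},\qquad\mathcal{B}_g(\varphi)=\max_e b(p,H,e).
\end{align}
Up to normalization, $b$ is H\"ormander's bracket \cite{Hormander} for the Helmholtz operator conjugated by $e^{\varphi/h}$. Section\,\ref{nodal} will show that localized waves fit under the envelope $e^{\varphi/h}$ wherever $\mathcal{B}_g(\varphi)>0$.

\begin{thm}\label{beam_thm}
There is a dense set of $g\in\mathcal{E}$ that admit a simple closed geodesic $\gamma$, a tubular neighborhood $T$ of $\gamma$, and a complex phase $S$ on $T$, with $dS$ and $\im S$ single-valued, such that the following hold.

(i) $g^{-1}(dS,dS)=1$ on $T$. The function $\im S$ is comparable to the squared distance from $\gamma$, and $d\re S$ and $d\im S$ are independent away from $\gamma$.

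(ii) The function $\varphi_0=-\im S$ satisfies $\mathcal{B}_g(\varphi_0)>0$ at points arbitrarily close to $\gamma$.

(iii) For every $K$ there are a sequence $h\rightarrow0$, tensors $\sigma_1=g^{-1}+O(h)$ on $M$, and phases $\Phi=S+O(h)$ on $T$, such that $U=e^{i\Phi/h}$ is single-valued and $L_1U=\varrho\,U$ with $\varrho=O(h^K)$. Here $L_1$ has coefficients $(\sigma_1,0)$, and the estimates hold in $C^\infty$.
\end{thm}
\begin{proof}
Start from any metric in $\mathcal{E}$, with elliptic geodesic $\gamma$. All changes of metric below can be made arbitrarily small in $C^\infty$.

\emph{Preparing the geodesic.} Since $n\geq3$, we can make $\gamma$ simple (compare Ref.\,\cite{Rademacher}). Near a crossing, move one strand onto a nearby geodesic segment that misses the others, bending it only away from the crossing. The new curve is a geodesic of $e^{2v}g$ if $v$ vanishes on it and has normal gradient equal to its curvature vector. Such a $v$ can be supported near the bends.

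Let $\ell$ be the length of $\gamma$ and let $(s,y)$ be Fermi coordinates. ``Periodic'' will mean single-valued on the tube. The Jacobi equation is $Y''+R(s)Y=0$. As in Ref.\,\cite{KT}, we can add any small periodic symmetric matrix $\delta R$ to $R$, by taking $v=-\frac12\delta R\,y\cdot y$ near $\gamma$.

From each conjugate pair of Floquet solutions choose the one, $Y_j$, with $\im(\bar Y_j\cdot Y_j')>0$, and let $e^{i\alpha_j}$ be its multiplier. These solutions span the unique invariant positive Lagrangian subspace. The matrix $Y=(Y_1,\dots,Y_m)$ is therefore invertible, and $\Gamma=Y'Y^{-1}=A+iB$ is symmetric and periodic, with $B>0$ and
\begin{align}\label{riccati}
B'+AB+BA=0,\qquad A'+A^2-B^2+R=0.
\end{align}
Perturb $B$ near $s=0$ so that $B'(0)$ is not a multiple of $B(0)$, which is possible because $m\geq2$. Redefine $A$ by the first of these equations and $R$ by the second. After this change, $A(0)$ is not a scalar matrix, and this property is open.

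Now add $\tau$ times the identity to $R$. First-order perturbation theory gives
\begin{align}
\frac{d\alpha_j}{d\tau}=\frac{\int_0^\ell|Y_j|^2ds}{2\im(\bar Y_j\cdot Y_j')}>0.
\end{align}
Hence, for all but countably many small $\tau$, we have $\nu\cdot\alpha\notin2\pi\mathbb{Z}$ for every nonzero $\nu\in\mathbb{N}^m$. Fix such a $\tau$.

\emph{The formal state.} For an operator with coefficients $(\sigma,0)$,
\begin{align}\label{conjugated}
Le^{i\Phi/h}=\left[\sigma(d\Phi,d\Phi)-ih\dv(\sigma\,d\Phi)-1\right]e^{i\Phi/h}.
\end{align}
Take $\sigma=g^{-1}$ and $\Phi=S+\sum_{j\geq1}h^j\Phi_j$, with $S=s+\frac12\Gamma y\cdot y+O(|y|^3)$, and expand the bracket in $h$ and $y$. By Eq.\,(\ref{riccati}), the terms of order $h^0$ and degree at most two vanish. Every other term has the form $2\mathcal{T}f+(\text{known periodic terms})$, where $f$ is the next homogeneous Taylor coefficient of $S$ or $\Phi_j$, and $\mathcal{T}=\partial_s+\Gamma y\cdot\partial_y$.

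The functions $\zeta=Y^{-1}y$ satisfy $\mathcal{T}\zeta=0$, and $\zeta^\nu$ has multiplier $e^{-i\nu\cdot\alpha}\neq1$. Thus $\mathcal{T}$ is invertible on periodic homogeneous polynomials of positive degree. In degree zero we simply integrate in $s$, so that $\Phi_j$ increases by a constant $c_j$ on each circuit. Borel's lemma now provides smooth $S$ and $\Phi_j$ on a fixed tube, for which the coefficient of each power of $h$ in the bracket is flat on $\gamma$, that is, vanishes there to infinite order.

\emph{Solving for the operator.} Near $\gamma$ we have $|d\re S\wedge d\im S|\geq c|y|$. Let $V_1,V_2$ be the vector fields dual to $d\re S,d\im S$ in the span of the two gradients. Each of their derivatives is bounded by a power of $1/|y|$. If $F$ is a flat complex function, then
\begin{align}
G=(\re F)\,V_1\otimes V_1+\tfrac12(\im F)(V_1\otimes V_2+V_2\otimes V_1)
\end{align}
is smooth, real, and flat, and $G(dS,dS)=F$.

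Apply this with $F=1-g^{-1}(dS,dS)$, cut $G$ off outside a thin tube, and add it to $g^{-1}$. By flatness, the change tends to zero in $C^\infty$ with the radius of the tube, and it preserves the Taylor series of $g$ on $\gamma$. This is the final choice of $g$, and (i) holds on a smaller tube $T$.

Given $K$, truncate $\Phi$ at order $h^K$ and put $\sigma_1=g^{-1}+\sum_{j=1}^{K}h^jG_j$. If $G_1,\dots,G_{j-1}$ are flat, the coefficient of $h^j$ in the bracket of Eq.\,(\ref{conjugated}) is $G_j(dS,dS)$ plus a flat function. We can therefore choose the $G_j$ in turn to cancel these coefficients on $T$, and cut them off outside $T$. Then $\varrho=O(h^K)$.

On each circuit $\Phi$ increases by $c(h)=\ell+\sum_{j=1}^K h^jc_j$. The current $J=|U|^2\sigma_1d\re\Phi$ satisfies $h\dv J=-|U|^2\im\varrho$. Its flux through $s=0$ is comparable to $h^{m/2}$, and its flux through $s=\ell$ is $e^{-2\im c/h}$ times as large. The lateral flux is exponentially small. The divergence theorem gives $e^{-2\im c/h}=1+O(h^{K-1})$, so $\im c=O(h^K)$. Subtracting $is\im c/\ell$ from $\Phi$ makes the increment real and preserves $\varrho=O(h^K)$. Finally, restrict $h$ to a sequence on which $\re c(h)/h\in2\pi\mathbb{Z}$. This proves (iii).

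\emph{Flexibility.} Put $\vartheta=\re S$, $p=\nabla\varphi_0$, and $H=\nabla^2\varphi_0$. By (i), $|\nabla\vartheta|^2=1+|p|^2$ and $\nabla\vartheta\perp p$. Differentiating these identities gives $(\nabla^2\vartheta)\nabla\vartheta=Hp$ and $H\nabla\vartheta=-(\nabla^2\vartheta)p$. It follows that $b(p,H,e_0)=0$ for $e_0=\nabla\vartheta/|\nabla\vartheta|$. Suppose some $v$ orthogonal to $p$ and $e_0$ has $\nabla^2\vartheta(p,v)\neq0$. Then $H(e_0,v)\neq0$, and rotating $e_0$ toward $\pm v$ makes $b$ positive.

Since $A=A(0)$ is not scalar, there are $y_0$ and $v_0\perp By_0$ with $ABy_0\cdot v_0\neq0$. At the point $(0,\varepsilon y_0)$ we have $p=-\varepsilon By_0+O(\varepsilon^2)$ and $e_0=\partial_s+O(\varepsilon)$. We may thus take $v=v_0+O(\varepsilon)$, and then $\nabla^2\vartheta(p,v)=-\varepsilon ABy_0\cdot v_0+O(\varepsilon^2)\neq0$. This proves (ii).
\end{proof}

Note that $|U|$ is comparable to $e^{\varphi_0/h}$. Because $d\re\Phi$ is bounded away from zero, we also have
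\begin{align}\label{nondeg}
|\re U|+|\nabla\re U|\geq c|U|.
\end{align}

The beam must now be continued to the rest of $M$, about which we know nothing. The danger is a resonance with some other mode. We will remove it by the averaging argument of Ref.\,\cite{Wegner}, using a perturbation that shifts every exterior mode but leaves the inner part of the beam untouched. Set $T_j=\{\im S<j\delta\}$, with $\delta>0$ so small that $T_9$ has compact closure in $T$.

\begin{thm}\label{continuation}
Fix $k$ and let $K$ be large. There are operators $L_2$, equal to $L_1$ on $T_1$, whose coefficients tend to $(g^{-1},0)$ in $C^{k+1}$, and real functions $u_1\in C^\infty(M)$, such that $L_2u_1=0$ outside $T_4$ and
\begin{align}
u_1=\re U+O_{|U|}(h^\infty),\qquad L_2u_1=O_{|U|}(h^K)\qquad\text{on }\bar T_4.
\end{align}
\end{thm}
\begin{proof}
Let $\chi_1$ be a cutoff supported in $T_8\setminus\bar T_1$ and equal to one on $T_7\setminus T_2$. Absorb $\chi_1L_1\re U$, using Eq.\,(\ref{nondeg}). For large $K$, the resulting operator $L'$ has coefficients tending to $(g^{-1},0)$ in $C^{k+1}$, and $L'\re U=(1-\chi_1)L_1\re U$.

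On $T_8\setminus\bar T_1$ choose a real vector field $X$, bounded in $C^\infty$, with $X\re\Phi=0$ and $X\im S=1$. The real operator
\begin{align}
\mathcal{D}=hX+(X\im\Phi)
\end{align}
annihilates $U$, and hence $\re U$. Let $\chi_2\geq0$ be supported in $T_7\setminus\bar T_1$ and equal to one on $T_6\setminus T_2$. Let $\chi_3\geq0$ vanish on $T_5$ and equal one outside $T_6$. The operators
\begin{align}
L^t=L'+t(\mathcal{D}^*\chi_2\mathcal{D}+\chi_3),\qquad0\leq t\leq h,
\end{align}
are of the form (\ref{class}), and their coefficients differ from those of $L'$ by $O(h)$ in $C^\infty$.

Consider them on $\Omega=M\setminus\bar T_2$ with Dirichlet conditions. For real $f\in H_0^1(\Omega)$, integration by parts gives
\begin{align}
\int_{T_6\setminus T_2}f\,\mathcal{D}f\geq\int_{T_6\setminus T_2}\left(X\im\Phi-\tfrac h2\dv X\right)f^2\geq\frac12\int_{T_6\setminus T_2}f^2.
\end{align}
Here the inner boundary term vanishes, the outer one is nonnegative because $X$ points outward, and $X\im\Phi=1+O(h)$. By the Cauchy-Schwarz inequality, $\mathcal{D}^*\chi_2\mathcal{D}+\chi_3\geq1/4$ on $H_0^1(\Omega)$. By the minimax principle, every Dirichlet eigenvalue of $L^t$ increases with $t$ at a rate of at least $1/4$. Only $O(h^{-n})$ of them start below $1$, and each lies in $[-h^{n+2},h^{n+2}]$ for a set of $t$ of measure at most $8h^{n+2}$. We can therefore choose $t\in[0,h]$ for which this interval contains no eigenvalue. Set $L_2=L^t$.

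Let $\chi_4$ be supported in $T_6$ and equal to one on $T_5$. On $\Omega$, the function $r=L_2(\chi_4\re U)$ vanishes in $T_5$, so each of its derivatives is $O(h^{-C}e^{-5\delta/h})$. Solve $L_2w=-r$ in $\Omega$ with Dirichlet conditions. Then $\|w\|_{L^2}\leq h^{-n-2}\|r\|_{L^2}$. Every derivative of the coefficients is bounded by a power of $1/h$, so interior elliptic estimates show that each derivative of $w$ is $O(h^{-C}e^{-5\delta/h})$ outside $T_3$.

Take $u_1=\chi_4\re U+\chi_5w$, where $\chi_5$ vanishes on $T_3$ and equals one outside $T_4$. Since $|U|\geq ce^{-4\delta/h}$ on $\bar T_4$, all of the claims follow.
\end{proof}

\section{Self-similar envelopes\label{envelope}}
A wave with envelope $e^{\varphi/h}$ oscillates with wave number $(1+|\nabla\varphi|^2)^{1/2}/h$. Our next task is thus to make $\int|\nabla\varphi|$ large while keeping $\mathcal{B}(\varphi)$ positive. We will do so by repeated corrugation, in the spirit of Ref.\,\cite{Nash}. A power of $h$ is gained provided that one step can be repeated with fixed constants.

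We begin in Euclidean space. Let $Q$ be a coordinate cube with center $x_Q$, side $\ell_Q$, and volume $|Q|$, and suppose $P_Q=|\nabla\varphi(x_Q)|>0$. On the unit cube define
\begin{align}
\phi(X)=\frac{\varphi(x_Q+\ell_QX)-\varphi(x_Q)}{\ell_QP_Q}.
\end{align}
Then $\mathcal{B}(\varphi)=(P_Q/\ell_Q)\,\mathcal{B}'(\phi)$, where $\mathcal{B}'$ and $b'$ are given by Eq.\,(\ref{bracket}) with $1+|p|^2$ replaced by $P_Q^{-2}+|p|^2$. For $|p|\geq1/2$, the function $b'$ is linear in $H$ and Lipschitz in $p$ with constant $C|H|$, uniformly in $P_Q$. We call $Q$ \emph{$(\theta,\eta)$-regular} if
\begin{align}
|\nabla^2\phi|\leq\eta,\qquad|\nabla^3\phi|\leq\eta^{3/2},\qquad\mathcal{B}'(\phi)(0)\geq\theta\eta.
\end{align}

A regular cube has one direction in which the bracket is positive. The step below first adds shallow ridges, which supply a second such direction on most of the cube. It then digs elongated wells, which increase the gradient.

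\begin{thm}\label{step}
There are $\kappa,\theta_0,\eta_0\in(0,1)$, depending only on $n$, and for each $\theta\in(0,1]$ there are $\eta(\theta),c_\theta,C_\theta>0$, with the following property. Let $Q$ be $(\theta,\eta)$-regular with $\eta\leq\eta(\theta)$, and let $0<\eta'\leq\eta_0$. Then $\phi$ can be changed, on a compact subset of the open unit cube, into a smooth $\tilde\phi$ such that $|\tilde\phi-\phi|\leq1$ and
\begin{align}\label{step_bounds}
\tfrac12\leq|\nabla\tilde\phi|\leq2,\quad\mathcal{B}'(\tilde\phi)\geq\frac{\theta\eta}{8},\quad|\nabla^2\tilde\phi|\leq\frac{C_\theta}{\sqrt\eta},\quad|\nabla^3\tilde\phi|\leq\frac{C_\theta}{\eta}.
\end{align}
Moreover, $Q$ contains nonoverlapping cubes $Q'$ of side $c_\theta\sqrt\eta\,\eta'\ell_Q\leq\ell_Q/4$ that are $(\theta_0,\eta')$-regular for the modified function and satisfy
\begin{align}\label{gain}
\sum_{Q'}|Q'|P_{Q'}\geq(1+\kappa^3)|Q|P_Q.
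\end{align}
\end{thm}
\begin{proof}
The number $\kappa$ will be small, depending only on $n$. Constants in $O(\cdot)$ may depend on $\theta$ but not on $\eta$. Choose an orthonormal frame in which $\nabla\phi(0)=e_n$ and $e_1$ realizes the maximum defining $\mathcal{B}'(\phi)(0)$. With $H=\nabla^2\phi(0)$, we have $\nabla\phi=e_n+O(\eta)$ and $\nabla^2\phi=H+O(\eta^{3/2})$.

\emph{Ridges.} The function $b'(e_n,H,\cdot)$ is the restriction to unit vectors of a quadratic form of norm at most $2\eta$, whose value at $e_1$ is at least $\theta\eta$. With $a=3+8/\theta$, it follows that
\begin{align}\label{two_directions}
b'(e_n,H,e)+a\eta(e\cdot e_2)^2\geq\theta\eta/2
\end{align}
for all unit $e\in\operatorname{span}(e_1,e_2)$. Fix a smooth $1$-periodic function $f$ with $f''=1$ outside an interval of length $\kappa^3$ in each period. Fix a cutoff $\chi$, supported in the open unit cube and equal to one on a concentric cube of volume $1-\kappa^3$. Set
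\begin{align}
w_1=a\eta\,d^2\chi(X)f(X\cdot e_2/d).
\end{align}
For $d$ small, depending on $\theta$, the Hessian of $w_1$ differs from $a\eta\chi f''\,e_2\otimes e_2$ by at most $\theta\eta/10$. Also, the part $\Sigma$ of the concentric cube that lies in the slabs where $f''=1$ has volume at least $1-3\kappa^3$.

Let $p_1=e_n+O(\eta)$ and $H_1=O(\eta)$ be the gradient and Hessian of $\phi+w_1$. Let $\Pi$ be the projection of $\operatorname{span}(e_1,e_2)$ onto $p_1^\perp$. If $e$ is the normalized projection of $e_1$, then $e\cdot e_2$ and $p_1\cdot e_2$ are $O(\eta)$, so the term containing $f''$ contributes only $O(\eta^3)$ to $b'$. For small $\eta$ this gives $\mathcal{B}'(\phi+w_1)\geq\theta\eta/2$ on the whole cube. On $\Sigma$, Eq.\,(\ref{two_directions}) gives
\begin{align}\label{plane}
b'(p_1,H_1,e)\geq\theta\eta/4\qquad\text{for all unit }e\in\Pi.
\end{align}

\emph{Wells.} Let $D=\operatorname{diag}(1,\dots,1,\sqrt\eta)$ in our frame, let $\ell_*=s\sqrt\eta$, and put $Z=DX/\ell_*$. The unit lattice cubes in $Z$ are boxes in $X$ of diameter at most $\sqrt n\,s$. Fix $s$, depending on $\theta$, so small that the boxes contained in $\Sigma$ have total volume at least $1-4\kappa^3$. Fix once and for all finitely many disjoint closed balls in the open unit cube, of total volume at least $1-\kappa^3$, and copy them into each such box.

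For one of these balls, with center $Z_0$ and radius $r$, set
\begin{align}
N=(Z-Z_0)/r,\qquad w_2=\kappa\ell_*rF(|N|^2).
\end{align}
Here $F(\tau)=0$ for $\tau\geq1$, and $F'(\tau)=e^{-1/(1-\tau)}$ for $\tau<1$. Note that $|F''|\leq C\sqrt{F'}$. Let $\tilde\phi$ be $\phi+w_1$ plus the sum of these wells. Inside a well,
\begin{align}
p=\nabla\tilde\phi=p_1+2\kappa F'\,DN,\qquad\nabla^2w_2=\frac{\kappa}{\ell_*r}\left(2F'D^2+4F''\,DN\otimes DN\right).
\end{align}
The size bounds in Eq.\,(\ref{step_bounds}), and $|\tilde\phi-\phi|\leq1$, follow at once.

Because $\Pi$ is two-dimensional, it contains a unit vector $e\perp DN$. This vector is also orthogonal to $p$, and $|De|^2\geq1/2$. Furthermore $|DN\cdot p_1|\leq2\sqrt\eta$, so $(DN\cdot p)^2\leq8\eta+8\kappa^2F'^2$. Discarding one nonnegative term, we obtain
\begin{align}
b'(p,\nabla^2w_2,e)\geq\frac{\kappa}{\ell_*r}\left(F'-128|F''|(\eta+\kappa^2F'^2)\right).
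\end{align}
For small $\kappa$ we have $128\kappa^2|F''|F'^2\leq F'/4$. We also have $128\eta|F''|\leq F'/4+C\eta^2$. The right-hand side is thus at least $\kappa F'/(2\ell_*)-O(\eta^{3/2})$. By Eq.\,(\ref{plane}), $b'(p,H_1,e)\geq\theta\eta/4-O(\eta)F'$. Adding the two estimates gives, for small $\eta$,
\begin{align}\label{well_margin}
\mathcal{B}'(\tilde\phi)\geq\frac{\theta\eta}{8}+\frac{\kappa F'}{4\ell_*}
\end{align}
in every well. This completes the proof of Eq.\,(\ref{step_bounds}).

\emph{New cubes.} Let $G$ be the union of the ellipsoids $|N|^2\leq1-\kappa^3$. For small $\eta$, we have on $G$
\begin{align}
\mathcal{B}'(\tilde\phi)\geq c_0/\ell_*,\qquad|\nabla^2\tilde\phi|\leq C_0/\ell_*,\qquad|\nabla^3\tilde\phi|\leq C_0/\ell_*^2.
\end{align}
The constants $c_0\leq1\leq C_0$ depend only on $\kappa$ and the fixed ball packing, and \emph{not} on $\theta$. Take the cubes of a coordinate grid of side $\eta'\ell_*/(2C_0)$ that lie in $G$. They are $(\theta_0,\eta')$-regular with $\theta_0=c_0/(4C_0)$. The semiaxes of the ellipsoids are at least a fixed multiple of $\ell_*$. If $\eta_0$ is small, the cubes therefore omit at most a volume $\kappa^3$ of $G$, and $|\nabla\tilde\phi|$ varies by a relative amount at most $\kappa^3$ on each.

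In a well, $|p|=(1+4\kappa^2F'^2|N'|^2)^{1/2}+O(\sqrt\eta)$, where $N'$ denotes the first $m$ components of $N$. The square root has mean at least $1+c_n\kappa^2$ over the well. The total volume discarded above is at most $C_n\kappa^3$, and $|p|\leq2$. Hence the left side of Eq.\,(\ref{gain}) is at least $(1+c_n\kappa^2-C_n'\kappa^3)|Q|P_Q$, where $c_n$ and $C_n'$ depend only on $n$. This suffices for small $\kappa$.
\end{proof}

We now iterate this step on $M$. From here on, $E=h^{-1/100}$.

\begin{thm}\label{envelope_thm}
There is $\beta=\beta(n)>0$ with the following property. Suppose $\mathcal{B}_g(\varphi_0)(x_*)>0$ and $g_h=g+O(h)$ in $C^\infty$. Then there are arbitrarily small coordinate balls $B_1\Subset B_2\Subset B_3$ about $x_*$, a constant $c>0$, and for each small $h$ a smooth function $\varphi$ on $\bar B_3$, such that

(i) $|\nabla\varphi|\geq1/E$, $\mathcal{B}_{g_h}(\varphi)\geq1/E$, and $|\nabla^j\varphi|\leq E$ for $j=1,2,3$;

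(ii) $\varphi\leq\varphi_0-c$ on $B_3\setminus B_1$;

(iii) there are nonoverlapping coordinate cubes $Q$, of side at least $1/E$, on which $\varphi\geq\varphi_0+c$ and $P_Q/2\leq|\nabla\varphi|\leq2P_Q$, and which satisfy $\sum_Q|Q|P_Q\geq h^{-2\beta}$.
\end{thm}
\begin{proof}
Use normal coordinates at $x_*$, and take $B_3$ so small that $\mathcal{B}_g(\varphi_0)>0$ on $\bar B_3$. Put $\varphi_1=\varphi_0+\varepsilon(r^2-|x|^2)$, where $r$ is less than the radius of $B_1$. For small $\varepsilon>0$ we still have $\mathcal{B}_g(\varphi_1)>0$ on $\bar B_3$, and $\varphi_1$ satisfies (ii).

For small $\eta$, the cube $Q_0$ centered at $0$ with side $\eta|\nabla\varphi_1(0)|/(2|\nabla^2\varphi_1(0)|)$ is $(\theta,\eta)$-regular, with $\theta$ independent of $\eta$. Let $\eta_*=\min(\eta_0,\eta(\theta_0))$. Apply Theorem\,\ref{step} to $Q_0$ with $\eta'=\eta_*$. Then apply it, with parameters $\theta_0$ and $\eta=\eta'=\eta_*$, to all of the resulting cubes, for $J$ further generations. Call the result $\varphi$. The product $\ell_QP_Q$ is at least halved in each generation, so $|\varphi-\varphi_1|=O(\eta)$ uniformly in $J$. For small $\eta$ it follows that $\varphi\geq\varphi_0+c$ on $Q_0$.

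On $Q_0$, the metric is Euclidean up to $O(\eta^2)$ and the Christoffel symbols are $O(\eta)$. Therefore
\begin{align}\label{compare}
|\mathcal{B}_g(\varphi)-\mathcal{B}(\varphi)|\leq C\left(\eta^2|\nabla^2\varphi|+\eta|\nabla\varphi|\right).
\end{align}
At a given point, apply Eq.\,(\ref{step_bounds}) in the smallest cube $Q$ that contains the point and was subjected to Theorem\,\ref{step}. If $Q=Q_0$, the right side of Eq.\,(\ref{compare}) is $O(\eta^{3/2})P_Q/\ell_Q$, while $\mathcal{B}(\varphi)\geq(\theta\eta/8)P_Q/\ell_Q$. Otherwise it is $O(\eta)P_Q/\ell_Q$, while $\mathcal{B}(\varphi)\geq(\theta_0\eta_*/8)P_Q/\ell_Q$. We now fix $\eta$ so small that $\mathcal{B}_g(\varphi)\geq\mathcal{B}(\varphi)/2$ in both cases.

After the first generation, all constants depend only on $n$. There is thus $C_*=C_*(n)>1$ such that the first three derivatives of $\varphi$, and the reciprocals of $|\nabla\varphi|$, $\mathcal{B}_g(\varphi)$, and the final side length, are at most $CC_*^J$. Take the largest $J$ with $CC_*^J\leq E/2$. Replacing $g$ with $g_h$ changes $\mathcal{B}$ by $O(hE)$, so (i) holds. By Eq.\,(\ref{gain}), the final cubes satisfy $\sum|Q|P_Q\geq c(1+\kappa^3)^J$. This gives (iii) with $\beta=\log(1+\kappa^3)/(400\log C_*)$.
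\end{proof}

\section{Waves with large nodal sets\label{nodal}}
We now fill the envelope $W=e^{\varphi/h}$ with waves. Each is again a complex Lagrangian germ with a density, localized this time at a point. Apply Theorem\,\ref{envelope_thm} at a point $x_*\in T_1$ furnished by Theorem\,\ref{beam_thm}, with $g_h=\sigma_1^{-1}$ and $\bar B_3\subset T_1$.

\begin{thm}\label{packets}
For each $x\in\bar B_2$ there are complex functions $v_x^0,\dots,v_x^m$, supported within distance $2h^{2/5}$ of $x$, and a real covector $\xi_x$ of length comparable to $(1+|\nabla\varphi(x)|^2)^{1/2}$. Uniformly in $x$, each $v=v_x^j$ has the following properties.

(i) $v=O_W(1)$ and $L_1v=O_W(h^K)$. At distances greater than $h^{2/5}/2$ from $x$, $v=O_W(h^\infty)$.

(ii) Within distance $h^{2/5}$ of $x$, $v=e^{\Psi/h}$ with $d\Psi=d\varphi(x)+i\xi_x+O(h^{1/3})$.

(iii) At each point within distance $h^{10}$ of $x$, $|v|$ is comparable to $W$. At such a point, the real-linear map sending $\omega\in\mathbb{C}^n$ to $W^{-1}(f,\nabla f)\in\mathbb{R}^{n+1}$, where $f=\re\sum_j\omega_jv_x^j$, has a right inverse of norm $O(h^{-2})$.
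\end{thm}
\begin{proof}
Use $g_h$-normal coordinates $z$ centered at $x$, and let $p$ and $H$ be the gradient and Hessian of $\varphi$ there. Rotate so that $e_n$ realizes the maximum in Eq.\,(\ref{bracket}). Put $\xi=(1+|p|^2)^{1/2}e_n$ and $\zeta=p+i\xi$, so that $\zeta\cdot\zeta=-1$. Define
\begin{align}
\mu=\frac{H(p,p)+H(\xi,\xi)}{|p|^2+|\xi|^2}\geq\frac1{2E},\qquad A=H-\mu I.
\end{align}
Then $A(p,p)+A(\xi,\xi)=0$. This is the compatibility condition for a real symmetric $B$ with $B\xi=Ap$ and $Bp=-A\xi$. Taking $B$ to vanish on pairs of vectors orthogonal to $p$ and $\xi$, we obtain $\Xi=A+iB$ with $\Xi\zeta=0$ and $|\Xi|\leq CE^2$.

Rescale by $z=E^{-2}Z$ and $\Psi=\varphi(x)+E^{-2}|\xi|\tilde\Psi(Z)$, and set $\hbar=hE^2/|\xi|$. The equation $L_1e^{\Psi/h}=0$ becomes
\begin{align}\label{rescaled}
\sigma_1(d\tilde\Psi,d\tilde\Psi)+\hbar\dv(\sigma_1d\tilde\Psi)+|\xi|^{-2}=0,
\end{align}
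whose coefficients are bounded in $C^\infty$ as functions of $Z$. We solve it in formal power series, $\tilde\Psi=\sum_l\hbar^l\tilde\Psi_l(Z)$, with $\partial_n\tilde\Psi_0(0)=i$ and with Cauchy data on $Z_n=0$. For $\tilde\Psi_0$, the data are the restriction of $(\zeta\cdot Z+\frac12E^{-2}\Xi Z\cdot Z)/|\xi|$. For $\tilde\Psi_1$, they are $0$ if $j=0$ and $Z_j$ if $1\leq j\leq m$. The remaining data are zero.

In the recursion, each new Taylor coefficient appears multiplied by $2i$ times a positive constant. Every coefficient is therefore determined, and is bounded independently of $h$ and $x$. Because $\zeta\cdot\zeta=-1$ and $\Xi\zeta=0$, the $2$-jet of $\tilde\Psi_0$ is the full quadratic polynomial written above. Truncate at a high order $N$ in $Z$ and $\hbar$. The error in Eq.\,(\ref{rescaled}) is then $O((|Z|+\hbar)^N)$, with the corresponding bounds for its derivatives.

For $|z|\leq2h^{2/5}$ we have $|Z|+\hbar\leq3h^{2/5}E^2$, which gives the formula for $d\Psi$ in (ii). We also have
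\begin{align}
\re\Psi-\varphi=-\tfrac12\mu|z|^2+O(E^5|z|^3)+O(h|Z|),
\end{align}
and $E^6|z|\rightarrow0$. Hence $|e^{\Psi/h}|\leq CW\exp(-|z|^2/(8Eh))$. Let $v_x^j$ be $e^{\Psi/h}$ times a cutoff at scale $h^{2/5}$. For $N$ large in terms of $K$, we obtain (i), (ii), and the first claim of (iii).

At $z=0$ we compute values and gradients, divided by $W(x)$. The function $\re v_x^0$ gives $(1,O(E/h))$, and $\im v_x^0$ gives $(0,|\xi|e_n/h+O(E^2))$. The order $\hbar$ part of Eq.\,(\ref{rescaled}) shows that $v_x^j-v_x^0$ has value $0$ and gradient $E^2(e_j+ip_je_n/|\xi|+O(\hbar))$. Its real part thus gives $(0,E^2(e_j+O(\hbar)))$. These $n+1$ vectors form a matrix whose inverse has norm $O(h^{-2})$. Moving a distance $h^{10}$ changes its entries by $O(h^6)$, which proves (iii).
\end{proof}

A random superposition of these waves, added to the beam, yields our main result.

\begin{thm}\label{main}
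Let $M$ be a closed connected manifold of dimension $n\geq3$, and let $\beta=\beta(n)>0$ be as in Theorem\,\ref{envelope_thm}. Every metric in a residual subset of $\mathcal{E}$ has a sequence of simple eigenvalues $\lambda_j^2\rightarrow\infty$ whose real eigenfunctions satisfy $|\mathcal{Z}(\psi_j)|\geq\lambda_j^{1+\beta}$.
\end{thm}
\begin{proof}
Let $\mathcal{O}_N$ be the interior of the set of metrics that have a simple eigenvalue $\lambda^2>N$ with $|\mathcal{Z}(\psi)|>\lambda^{1+\beta}$. By Baire's theorem, it is enough to show that each $\mathcal{O}_N\cap\mathcal{E}$ is dense in $\mathcal{E}$. We therefore take $g$ as in Theorem\,\ref{beam_thm} and $k>n/2$, and approximate $g$ in $H^k$ by elements of $\mathcal{O}_N$. The number $K$ will be large in terms of $k$ and $n$.

Choose $O(h^{-10n})$ points $x\in\bar B_2$ such that each point of $\bar B_2$ is within $h^{10}$ of one of them. With independent standard complex Gaussians $\omega_{x,j}$, set
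\begin{align}
u=u_1+V,\qquad V=\re\sum_{x,j}\omega_{x,j}v_x^j.
\end{align}
Let $W_*=|U|+W$ on $B_3$ and $W_*=|U|$ on the rest of $\bar T_4$. With probability tending to one, all $|\omega_{x,j}|\leq1/h$. On this event $V=O_W(h^{-p_0})$, where $p_0=10n+1$. Since $L_2=L_1$ on $T_1$, we then have
\begin{align}\label{upper}
u=O_{W_*}(h^{-p_0}),\qquad L_2u=O_{W_*}(h^{K-p_0})\qquad\text{on }\bar T_4,
\end{align}
and $L_2u=0$ elsewhere.

\emph{There are no degenerate zeros.} Let $\mathcal{S}$ be the subset of $B_3$ on which $|U|\leq h^{-p_0-3}W$. By Theorem\,\ref{envelope_thm}(ii), $\mathcal{S}\subset B_1$ for small $h$. On $\bar T_4\setminus\mathcal{S}$ we have $|V|+|\nabla V|\leq Ch|U|$, so Eq.\,(\ref{nondeg}) gives $|u|+|\nabla u|\geq cW_*$.

At a point of $\mathcal{S}$, Theorem\,\ref{packets}(iii) shows that the Gaussian vector $W^{-1}(u,\nabla u)$ has covariance at least $ch^4I$. The probability that $|u|+|\nabla u|\leq\varepsilon W$ at that point is therefore at most $C(\varepsilon/h^2)^{n+1}$. Within distance $h^2$ of $\mathcal{S}$, Eq.\,(\ref{upper}) bounds the first two derivatives of $u$ by $Ch^{-2p_0-7}W$, and $W$ varies by a factor $1+o(1)$ over such distances. Take a net in $\mathcal{S}$ of spacing $\varepsilon h^{2p_0+8}$. A union bound shows that $|u|+|\nabla u|\geq\varepsilon W/4$ on all of $\mathcal{S}$, apart from a further event of probability at most
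\begin{align}
C\varepsilon\,h^{-2(n+1)-n(2p_0+8)}.
\end{align}
Choose $\varepsilon$ to be a power of $h$ that makes this tend to zero. We conclude that, with probability tending to one,
\begin{align}\label{lower}
|u|+|\nabla u|\geq h^{p_1}W_*\qquad\text{on }\bar T_4,
\end{align}
where $p_1$ depends only on $n$.

\emph{There are many sign changes.} Let $Q$ be one of the cubes in Theorem\,\ref{envelope_thm}(iii), and let $\hat Q$ be the concentric cube of half the side. Choose $\tau_Q\leq h$, comparable to $h(1+P_Q^2)^{-1/2}$, so that $c\leq\tau_Q|\xi_x|/h\leq1$ for all $x\in Q$. Fix $y\in\hat Q$ and put $y_l=y+\tau_Qe_l$, where $e_l$ is a coordinate vector.

The waves centered within $\frac34h^{2/5}$ of $y$ have their centers in $Q$. By Theorem\,\ref{packets}(ii) and the bound $|\nabla^2\varphi|\leq E$, they satisfy
\begin{align}
v_x^j(y_l)=v_x^j(y)\exp\left(\frac{\tau_Q}{h}\left(\partial_l\varphi(y)+i\xi_{x,l}\right)+o(1)\right).
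\end{align}
All other waves are $O_W(h^\infty)$ at $y$ and $y_l$, whereas $\sum|v_x^j(y)|^2\geq cW(y)^2$. The correlation coefficient of $V(y)$ and $V(y_l)$ is thus, up to $o(1)$, the average of $\cos(\tau_Q\xi_{x,l}/h)$ with weights $|v_x^j(y)|^2$.

Since $\sum_l(1-\cos(\tau_Q\xi_{x,l}/h))\geq c$, this coefficient is at most $1-c'$ for some $l$. Centered jointly Gaussian variables with correlation $r$ have opposite signs with probability $\arccos(r)/\pi$. On $Q$, the function $u_1$ is exponentially smaller than $W$, so adding it changes this probability by $o(1)$. Hence $u(y)u(y_l)<0$ with probability bounded below, for some $l$ depending on $y$.

Now set
\begin{align}
\mathcal{N}=\sum_Q\sum_{l=1}^n\frac{\left|\{y\in\hat Q:u(y)u(y_l)<0\}\right|}{\tau_Q},\qquad\mathcal{N}_*=\sum_Q\frac{|Q|}{\tau_Q}\geq ch^{-1-2\beta}.
\end{align}
We have $0\leq\mathcal{N}\leq n\mathcal{N}_*$, and the expectation of $\mathcal{N}$ is at least $c\mathcal{N}_*$. Therefore $\mathcal{N}\geq c\mathcal{N}_*/2$ with probability bounded below. On a line parallel to $e_l$, each zero of $u$ accounts for a set of $y$ of length at most $\tau_Q$. Integrating over such lines, and using the fact that projections do not increase area, gives $\mathcal{N}\leq C|\mathcal{Z}(u)\cap B_2|$. For each small $h$ in our sequence, we can thus choose the $\omega_{x,j}$ so that Eqs.\,(\ref{upper}) and (\ref{lower}) hold and
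\begin{align}\label{area}
|\mathcal{Z}(u)\cap B_2|\geq ch^{-1-2\beta}.
\end{align}

\emph{The wave is an eigenfunction.} Equations\,(\ref{upper}) and (\ref{lower}) verify Eq.\,(\ref{absorb_hyp}) for $r=L_2u$, with an exponent $p$ depending only on $n$. Absorb $r$. If $K$ is large, we obtain an operator that annihilates $u$ and whose coefficients tend to $(g^{-1},0)$ in $C^{k+1}$. Theorem\,\ref{convert} then gives metrics $\tilde g\rightarrow g$ in $H^k$, for which $\lambda^2=h^{-2}$ is a simple eigenvalue whose eigenfunction has the same zeros as $u$.

By Eq.\,(\ref{lower}), these zeros are nondegenerate in $B_2$. A simple eigenvalue and its normalized eigenfunction depend continuously on the metric, the latter in $C^1$. By the implicit function theorem, the nodal area in $B_2$ is lower semicontinuous at $\tilde g$. Equation\,(\ref{area}) now shows that $\tilde g\in\mathcal{O}_N$ for small $h$.
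\end{proof}

\section{Discussion\label{discussion}}
We have shown that Yau's upper bound is not a generic property of smooth metrics on any closed manifold of dimension at least three. Theorems\,\ref{beam_thm} and\,\ref{continuation} realize a geometric semiclassical state, tail included, near any metric with an elliptic geodesic. Theorems\,\ref{envelope_thm} and\,\ref{packets} replace part of the tail with a more rapidly oscillating field. Theorem\,\ref{convert} turns the result into an eigenfunction that survives perturbation, and Theorem\,\ref{main} draws the generic conclusion.

The set $\mathcal{E}$ accumulates at the most familiar geometries. Adding a small generic positive diagonal matrix to the Jacobi operator of a closed geodesic shows that round spheres and flat tori lie in its closure. Power-law violations therefore occur arbitrarily close to these metrics in every dimension $n\geq3$. Analytic metrics are also dense in $\mathcal{E}$, and they obey Yau's bound. Since each open set $\mathcal{O}_N$ contains a dense set of them, the constant in the Donnelly-Fefferman theorem is unbounded on the analytic metrics in every nonempty open subset of $\mathcal{E}$.

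The hypothesis $n\geq3$ enters most importantly through Eq.\,(\ref{bracket}). On a surface the direction $e$ is fixed up to sign, whereas in higher dimensions it can be turned away from the concave directions of the envelope. The exponent $\beta$ produced by the proof is very small, and we have made no attempt to approach the upper bound of Ref.\,\cite{Logunov}.

Our argument says nothing about metrics outside the closure of $\mathcal{E}$, nor about measure-theoretic notions of a typical metric. It relies on a region where an eigenfunction is exponentially small, and we produce that region with a stable orbit. This suggests a question about geometries that have no stable orbits. Does Yau's upper bound hold for every smooth metric of negative curvature?

\end{document}
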